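# The realization problem for unstable algebras at large primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finitely generated, evenly graded, connected unstable algebra over the mod $p$ Steenrod algebra is the cohomology of a space whenever $p$ is large compared with a presentation of the underlying algebra. This settles Steenrod's realization problem, away from finitely many primes, for every finitely generated, evenly graded, connected ring $R$. The ring $R[1/n]$ is a cohomology ring for some $n$ if and only if $R/p$ admits Steenrod operations for almost all $p$. With finitely many exceptions, the primes at which $R$ is realizable are those modulo which a certain integer polynomial has a root.

**Contents.** 1. Introduction. 2. Atlases. 3. The atlas of an unstable algebra. 4. Divided power forms and spatial realization. 5. Realizing an atlas. 6. The main results.

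## 1. Introduction

Fix a prime $p$. An unstable algebra $K$ over the Steenrod algebra $\mathcal A_p$ is *realizable* if it is isomorphic to $H^*(X;\mathbb F_p)$ for some space $X$. The aim of this paper is to show that every finitely generated, evenly graded, connected unstable algebra is realizable, provided that $p$ is large compared with a presentation of its underlying algebra. It follows that, for a ring of this kind and outside a finite set of primes, the existence of Steenrod operations is the only obstruction to being a cohomology ring.

The question goes back to Steenrod [St]. Over $\mathbb Q$, Quillen [Qu] and Sullivan [Su] showed that every simply connected graded commutative algebra of finite type is realizable. At a prime this fails even in the presence of Steenrod operations, as the theorems on Hopf invariant one show [Ad, Li].

Positive results have concerned special classes of algebras. The work of Clark–Ewing [CE] and Adams–Wilkerson [AW] shows that a polynomial unstable algebra is realizable if the degrees of its generators are even and prime to $p$. Andersen and Grodal [AG] completed the classification of polynomial cohomology rings. Finite-dimensional algebras at large primes are accessible through tame homotopy theory [Dw, An]. There are also realization theorems for certain Stanley–Reisner rings [DJ, Ta, ST].

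For an arbitrary unstable coalgebra $C$, Blanc [Bl] constructed an infinite sequence of obstructions in André–Quillen cohomology. Biedermann, Raptis and Stelzer [BRS] refined this to a tower which, for simply connected $C$, converges to the space $\mathcal M_{\rm Top}(C)$ of realizations. That description leaves open when $\mathcal M_{\rm Top}(C)$ is non-empty, and this is the question we address.

To state the results, say that an evenly graded, connected, commutative algebra has *complexity $\le N$* if it has a presentation with at most $N$ generators in which all generators and relations have degree at most $N$. No condition is placed on the relations, and nilpotent elements are allowed.

**Theorem 6.1.1.** *For every $N$ there is a number $p_0(N)$ with the following property. If $p>p_0(N)$, then every evenly graded connected unstable $\mathcal A_p$-algebra of complexity $\le N$ is isomorphic, as an unstable algebra, to the mod $p$ cohomology of a simply connected space.*

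Thus the realization space of the dual coalgebra is non-empty. The theorem is not a statement about a range of degrees. If $K$ is infinite-dimensional, the reduced powers act non-trivially however large $p$ is, and the isomorphism holds in all degrees.

For a fixed ring we obtain the following two theorems.

**Theorem 6.1.2.** *Let $R$ be a finitely generated, evenly graded, commutative ring with $R^0=\mathbb Z$. There is a non-zero polynomial $f_R\in\mathbb Z[t]$ such that, for all but finitely many primes $p$, the following are equivalent:*

1. *$R/p$ admits the structure of an unstable $\mathcal A_p$-algebra;*
2. *$R/p\cong H^*(X;\mathbb F_p)$ for some space $X$;*
3. *$R\otimes\mathbb Z_p\cong H^*(X;\mathbb Z_p)$ for some space $X$;*
4. *$f_R$ has a root modulo $p$.*

For polynomial rings, the primes in question are described by congruences [AG]. In general they are not (Example 6.3.2).

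**Theorem 6.2.1.** *For $R$ as above, the following are equivalent:*

1. *$R/p$ admits the structure of an unstable $\mathcal A_p$-algebra for all but finitely many $p$;*
2. *there are an integer $n\ge1$ and a simply connected space $X$ with $H^*(X;\mathbb Z[1/n])\cong R[1/n]$.*

The evenness hypothesis in Theorem 6.1.1 cannot be dropped. Proposition 6.3.3 gives a non-realizable unstable algebra at every odd prime, with a presentation independent of the prime. We do not estimate $p_0(N)$, and we do not classify the realizations.

The proofs rest on the notion of an *atlas* for a graded algebra. This is a finite diagram of algebras on which vector groups act by translation, subject to a finiteness condition. Its definition makes no reference to a prime or to Steenrod operations. There are two main technical results.

**Theorem 3.4.1.** *For every $N$ there is an $N'$ such that, for $p>N'$, every evenly graded connected unstable algebra of complexity $\le N$ has an unstable atlas of size $\le N'$.*

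**Theorem 5.2.1** (in brief). *A $\mathbb Z_p$-algebra with an atlas of size and threshold $\le N$ is a cohomology ring if $N\ge 2$ and $p>4N+4$.*

Atlases of bounded size form finitely many algebraic families. At large primes they therefore lift from $\mathbb F_p$ to $\mathbb Z_p$, in the spirit of the Ax–Kochen principle [AK]. This joins the two results.

The atlas of an unstable algebra is a part of the centralizer diagram studied by Jackowski–McClure [JM], Dwyer–Wilkerson [DW2] and Henn [He]. The full diagram grows with $p$. The new point is that a part of bounded size suffices. The realization of an atlas uses the divided power de Rham complex of Grothendieck, Cartan [Ca] and Miller [Mi] in low degrees, and homotopy colimits in high degrees.

Here is an outline of the paper. Section 2 defines atlases and studies them in families. Section 3 constructs the atlas of an unstable algebra from Lannes' functor $T$. Section 4 attaches to each algebra, functorially, a space with the right cohomology in low degrees. Section 5 corrects these spaces, one object of the atlas at a time. Section 6 proves the main theorems and gives examples.

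## 2. Atlases

This section is purely algebraic. Subsection 2.1 recalls some uniform bounds from commutative algebra. Subsection 2.2 defines atlases, and Subsection 2.3 shows that those of bounded size come in finitely many smooth families.

Unless stated otherwise, an *algebra* over a commutative ring $\Lambda$ is a commutative graded $\Lambda$-algebra $A$ concentrated in even non-negative degrees, with $A^0=\Lambda$. We write $A^+$ for its augmentation ideal. Modules are graded in the same way, and maps preserve degrees.

### 2.1. Bounded complexity

**Definition 2.1.1.** An algebra or module has *complexity $\le N$* if it has a homogeneous presentation with at most $N$ generators in which all generators and relations have degree $\le N$. When $N$ is fixed, a number is *bounded* if it has an upper bound depending only on $N$, and in particular not on the ground field. An algebra or module is bounded if its complexity is.

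**Lemma 2.1.2.** *Let $A$ be a bounded algebra over a field.*

*(a) Kernels, images and cokernels of maps between bounded $A$-modules are bounded. Hence $\operatorname{Tor}_i^A(M,M')$ is bounded if $M$, $M'$ and $i$ are.*

*(b) The annihilator of a bounded module has boundedly many minimal primes. A bounded module of finite length has bounded length.*

*Proof.* We may replace $A$ by a polynomial ring mapping onto it. We use the following classical bounds, which are independent of the field [vdDS]. The solutions of a homogeneous linear system of bounded size and degree are generated in bounded degree. An ideal generated in bounded degree has boundedly many minimal primes and contains a bounded power of its radical. The first statement gives (a). The second, applied to the zeroth Fitting ideal, gives (b). ∎

### 2.2. Translation actions and atlases

For a finitely generated free $\Lambda$-module $V$, let $S_V$ be the symmetric algebra on $V^*$, placed in degree $2$. It is a Hopf algebra in which $V^*$ is primitive. An *action* of $V$ on an algebra $A$ is a comodule algebra structure $\kappa\colon A\to S_V\otimes A$. Composing with the augmentation of $A$ gives the *orbit map* $A\to S_V$. The action is *free* if the orbit map is onto. We write $M^V$ for the invariants of a comodule $M$.

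Suppose that the action is free, and lift a basis of $V^*$ to $y_1,\dots,y_r\in A^2$. This defines a map of comodule algebras $S_V\to A$. If $M$ is an $A$-module with a compatible coaction, the fundamental theorem on Hopf modules gives natural isomorphisms
$$S_V\otimes M^V\cong M,\qquad M^V\cong M/(y_1,\dots,y_r)M. \tag{2.2.1}$$

Let $\mathcal I$ be a finite skeletal category in which every endomorphism is invertible. For $\sigma\in\mathcal I$, let $\mathcal I_\sigma$ be the full subcategory of $\sigma\downarrow\mathcal I$ on the non-invertible morphisms. For a functor $F$ on a category $\mathcal J$, let $C^s(\mathcal J;F)=\prod_{j_0\to\dots\to j_s}F(j_s)$ be the usual complex computing $\lim^sF$.

**Definition 2.2.2.** An *atlas* over $\Lambda$ consists of a category $\mathcal I$ as above with an initial object $o$, a functor $\sigma\mapsto V_\sigma$ to finitely generated free $\Lambda$-modules, a functor $\sigma\mapsto A_\sigma$ to finitely presented, degreewise free $\Lambda$-algebras, and a free action of $V_\sigma$ on $A_\sigma$ for each $\sigma$. We require:

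(i) For each morphism $\sigma\to\tau$, the map $A_\sigma\to A_\tau$ is finite and $V_\sigma$-equivariant. Here $V_\sigma$ acts on $A_\tau$ through $V_\sigma\to V_\tau$.

(ii) There is a number $D$ such that, for each $\sigma$, the complex
$$0\to A_\sigma^{V_\sigma}\to C^0(\mathcal I_\sigma;A^{V_\sigma})\to C^1(\mathcal I_\sigma;A^{V_\sigma})\to\cdots \tag{2.2.3}$$
is exact in all internal degrees $>D$. Here $A^{V_\sigma}$ is the functor $(\sigma\to\tau)\mapsto A_\tau^{V_\sigma}$.

We call this an atlas *for* $A_o$, with *threshold* $\le D$. It has *size* $\le N$ if $\mathcal I$ has at most $N$ morphisms and every $A_\sigma$ has complexity $\le N$. An *unstable atlas* is an atlas over $\mathbb F_p$ in which the $A_\sigma$ are unstable algebras, and the maps between them and the coactions commute with the Steenrod operations.

**Example 2.2.4.** A finite-dimensional algebra over a field has an atlas with one object and $V_o=0$. If a finite group $G$ of order prime to the characteristic acts on a vector space $V$, then $S_V^G$ has an atlas with two objects $o$ and $\tau$. It is given by $V_o=0$, $\operatorname{Aut}(\tau)=G$, $V_\tau=V$ and $A_\tau=S_V$.

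**Lemma 2.2.5.** *If $\mathcal I$ has at most $N$ morphisms and $N!$ is invertible in $\Lambda$, then $\lim^s F=0$ for all $s\ge N$ and all functors $F$ from $\mathcal I_\sigma$ to $\Lambda$-modules.*

*Proof.* Restrict $F$ to the groupoid of isomorphisms, and embed $F$ in the right Kan extension of this restriction. The Kan extension has no higher limits, since the automorphism groups have invertible order. It agrees with $F$ at any object $j$ such that $F$ vanishes on all targets of non-invertible morphisms out of $j$. Now repeat the construction with the cokernel. Chains of non-invertible morphisms have length $<N$, so we obtain an acyclic resolution of length $<N$. ∎

### 2.3. Families of atlases

**Proposition 2.3.1.** *Fix $N$. There are positive integers $n$ and $D$, and finitely many atlases, each defined over an integral domain $\Lambda_i$ that is smooth over $\mathbb Z$, such that:*

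*(a) every base change of one of them is an atlas of size $\le N$ and threshold $\le D$;*

*(b) every atlas of size $\le N$ over a field in which $n$ is invertible is isomorphic to such a base change.*

*If $R$ is a $\mathbb Z$-algebra of complexity $\le N$, the same holds with all atlases required to be atlases for base changes of $R$.*

*Proof.* There are finitely many choices for $\mathcal I$, for the ranks of the $V_\sigma$, and for the numbers and degrees of the generators and of a sufficient set of relations of each $A_\sigma$. Fix one choice. The remaining data are finitely many coefficients. They give the relations, the maps $V_\sigma\to V_\tau$, and the images of the generators under the maps $A_\sigma\to A_\tau$ and under the coactions. We regard them as coordinates on an affine space over $\mathbb Z$. For the last assertion, we fix the presentation of $A_o$ to be that of $R$.

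By Noetherian induction, it suffices to treat a dense open subset of each integral closed subscheme $\operatorname{Spec}\Lambda$ of this affine space. If $\Lambda$ has positive characteristic, we discard it by making $n$ a multiple of the characteristic. Otherwise we claim that, after inverting a non-zero element, $\Lambda$ is smooth over $\mathbb Z$ and one of two cases occurs. Either the data form an atlas after every base change, with a fixed threshold, or they form an atlas over no field under $\Lambda$.

We use generic freeness in its graded form [Ei, Theorem 14.4]: a finitely generated graded module over a finitely generated graded $\Lambda$-algebra becomes degreewise free after inverting a non-zero element of $\Lambda$.

Invert $N!$, make $\Lambda$ smooth by generic smoothness, and make the $A_\sigma$ degreewise free. The data define functors, actions and equivariant maps if and only if finitely many elements of free $\Lambda$-modules vanish. If one of these elements is non-zero, we invert one of its coordinates and are in the second case.

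Next make the cokernels of the maps $A_\sigma^2\to V_\sigma^*$ and the algebras $A_\tau/A_\sigma^+A_\tau$ degreewise free. Then the actions are free and the maps finite either over $\Lambda$ or over no field under $\Lambda$. Assume the former.

The terms of (2.2.3) are now finitely generated modules over the finitely generated algebra $A_\sigma^{V_\sigma}$, and they commute with base change by (2.2.1). In cohomological degrees $\le N$, make these terms, the cohomology, and the kernels, images and cokernels of the differentials degreewise free. The cohomology in degrees $<N$ then commutes with base change. In the remaining degrees it always vanishes, by Lemma 2.2.5. If the cohomology lies in finitely many internal degrees we are in the first case, and otherwise in the second. ∎

## 3. The atlas of an unstable algebra

In this section $p$ is odd and $k=\mathbb F_p$. Subsection 3.1 collects the known facts about Lannes' functor that we need. Subsection 3.2 proves bounds that are uniform in $p$. Subsection 3.3 uses them to single out a category of bounded size, and Subsection 3.4 shows that it carries an atlas.

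### 3.1. Preliminaries

The functor $T_V$ preserves evenly graded objects. On evenly graded unstable modules, and on evenly graded unstable algebras that need not be connected, it is left adjoint to $S_V\otimes-$. It is exact, commutes with tensor products, and is the identity on finite modules. Moreover, $T_{V\oplus W}=T_WT_V$. See [La] and [Sc, Chapter 3].

Let $K$ be a finitely generated unstable algebra. There are finitely many maps of unstable algebras $f\colon K\to S_V$, and $T_VK=\prod_fT_fK$ with each $T_fK$ connected. An unstable $K$-module $M$ has a corresponding decomposition $T_VM=\prod_fT_fM$. The maps of unstable algebras $S_V\to S_W$ are exactly the maps $\alpha^*$ induced by linear maps $\alpha\colon W\to V$.

Let $\mathcal E$ be the category of pairs $\sigma=(V_\sigma,f_\sigma)$ with $f_\sigma\colon K\to S_{V_\sigma}$. A morphism $\sigma\to\tau$ is a linear map $\alpha\colon V_\sigma\to V_\tau$ with $\alpha^*f_\tau=f_\sigma$. We write $K_\sigma=T_{f_\sigma}K$. This is a covariant functor on $\mathcal E$, with value $K$ when $V_\sigma=0$. We call a morphism *inert* if it induces an isomorphism $K_\sigma\to K_\tau$.

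By adjunction, the maps $g\colon K_\sigma\to S_W$ correspond to the extensions $h\colon K\to S_{V_\sigma\oplus W}$ of $f_\sigma$, and
$$T_gK_\sigma=T_hK. \tag{3.1.1}$$
Addition in $V_\sigma$ defines an action of $V_\sigma$ on $K_\sigma$ by a map of unstable algebras, and the maps $K_\sigma\to K_\tau$ are equivariant. The orbit map corresponds to the pullback of $f_\sigma$ along the addition $V_\sigma\oplus V_\sigma\to V_\sigma$. Its restriction to $K$ is $f_\sigma$.

Rector's category $\mathcal R\subset\mathcal E$ is the full subcategory of pairs for which $f_\sigma$ is finite [Re]. Its morphisms are injective, and $\dim V_\sigma$ is at most the Krull dimension of $K$.

Finally, let $S=S_V$ and let $U\subset V$ be a subspace. The component of $T_US$ at the restriction map $S\to S_U$ is $S$ itself, with $U$ acting by translation. For an unstable $S$-module $M$, write $M_U$ for the corresponding component of $T_UM$. This is an exact functor on unstable $S$-modules, with natural maps $M\to M_U\to M_{U'}$ for $U\subset U'$.

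We use the following results.

**(F1)** [AW, Re] If $M$ is a finitely generated unstable $K$-module, then every minimal prime of its annihilator is the kernel of a finite map of unstable algebras $K\to S_W$. In particular, for $K=S_V$ the support of $M$ is a union of linear subspaces of $V$.

**(F2)** [DW2, §4], [He, Corollary 1.12 and §4] Each $K_\sigma$ is a finitely generated $K$-module. The inclusion $\mathcal R\subset\mathcal E$ has a left adjoint $\sigma\mapsto\bar\sigma$, which divides $V_\sigma$ by the largest subspace on which $f_\sigma$ is trivial. The unit $\sigma\to\bar\sigma$ is inert.

**(F3)** [DW1] If $M$ is a finitely generated unstable $S_V$-module, then $M\to M_U$ becomes an isomorphism after inverting the linear forms that do not vanish on $U$.

The theorem in [DW1] is stated for modules over $H^*(BV)$. Applying it to $H^*(BV)\otimes_{S_V}M$ gives (F3), since $H^*(BV)$ is free over $S_V$.

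### 3.2. Uniform bounds

We will twice use the following observation.

$(*)$ Let $L$ be a bounded $S_U$-module and $Q$ a graded vector space. If some map $L\to S_U\otimes Q$ becomes onto over the fraction field of $S_U$, then $Q$ has bounded dimension and bounded top degree.

Indeed, $\dim Q$ is at most the number of generators of $L$. If these generators have degree $\le d$, then the image lies in $S_U\otimes Q^{\le d}$.

Say that a set $\Sigma$ of subspaces of $V$ *controls* an unstable $S_V$-module $M$ if $M_U\to M_{U'}$ is an isomorphism whenever $U\subset U'$ are contained in the same members of $\Sigma$. Any larger set then controls $M$ too. If $\Sigma$ controls two terms of a short exact sequence, it controls the third.

**Lemma 3.2.1.** *Let $V$ have bounded dimension, put $S=S_V$, and let $M$ be a bounded unstable $S$-module.*

*(a) The module $M_U$ is bounded for every $U\subset V$.*

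*(b) The module $M$ is controlled by boundedly many subspaces.*

*Proof.* (a) The subspace $U$ acts freely on $S$, with invariants $S_{V/U}$, and acts compatibly on $M_U$. By (2.2.1), $M_U=S\otimes_{S_{V/U}}M'$, where $M'=(M_U)^U$ is an unstable $S_{V/U}$-module. So a minimal free resolution of $M_U$ is induced from $S_{V/U}$. The composite $S_{V/U}\to S\to S_U$ is trivial in positive degrees, and therefore
$$\operatorname{Tor}^S_i(S_U,M_U)\cong S_U\otimes\operatorname{Tor}_i^S(k,M_U).$$
By (F3), the map to this module from $\operatorname{Tor}^S_i(S_U,M)$ is an isomorphism over the fraction field of $S_U$. For $i=0,1$ its source is bounded, by Lemma 2.1.2. Now $(*)$ bounds the generators and relations of $M_U$.

(b) We use induction on the dimension of the support, starting from $M=0$. By (F1) and Lemma 2.1.2, the components of the support are boundedly many subspaces $U_1,\dots,U_r$.

Write $M_{U_j}=S\otimes_{S_{V/U_j}}M'$ as in (a). Each component of its support is the preimage of a cone in $V/U_j$, and so contains $U_j$. On the other hand, $M_{U_j}$ agrees with $M$ at the generic point of $U_j$, by (F3). Hence its support is exactly $U_j$, and $M'$ is finite-dimensional.

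Filtering $M'$ by degree gives a finite filtration of $M_{U_j}$ by unstable submodules, with quotients $S_{U_j}\otimes Q$ where $Q$ is concentrated in one degree. The module $(S_{U_j}\otimes Q)_U$ is $S_{U_j}\otimes Q$ if $U\subset U_j$ and zero otherwise. Thus $\{U_j\}$ controls $M_{U_j}$.

The map $M\to\bigoplus_jM_{U_j}$ is an isomorphism at the generic point of every $U_j$. Its kernel and cokernel therefore have support of smaller dimension. They are bounded by (a) and Lemma 2.1.2, so the induction hypothesis applies to them. ∎

To pass from modules to algebras we apply $T$ to a bar complex. This adapts the use of Kähler differentials in [DW3].

**Proposition 3.2.2.** *Let $K$ be a bounded unstable algebra and $\sigma=(V,f)\in\mathcal R$.*

*(a) The algebra $K_\sigma$ is bounded.*

*(b) There is a set $\Sigma$ of boundedly many subspaces of $V$ such that $(U,f|_U)\to(U',f|_{U'})$ is inert whenever $U\subset U'$ are contained in the same members of $\Sigma$.*

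*Proof.* Put $S=S_V$ and $K_U=T_{f|_U}K$. The map $f$ makes $S\otimes K$ an augmented $S$-algebra. Its bar complex has terms $S\otimes K^{\otimes i}$ and is a complex of unstable $S$-modules. Its homology $H_i=\operatorname{Tor}_i^{S\otimes K}(S,S)$ is bounded for $i\le2$, by Lemma 2.1.2.

Applying $(-)_U$ gives the bar complex of $S\otimes T_UK$. The augmentation factors through the direct factor $S\otimes K_U$. Hence
$$(H_i)_U\cong\operatorname{Tor}_i^{S\otimes K_U}(S,S),$$
naturally in $U$.

(a) For $U=V$ the augmentation is given by the orbit map $K_\sigma\to S$. The coaction defines an $S$-algebra automorphism of $S\otimes K_\sigma$ that identifies this augmentation with the trivial one. So $(H_i)_V\cong S\otimes\operatorname{Tor}_i^{K_\sigma}(k,k)$. By (F3) and $(*)$, the spaces $\operatorname{Tor}_i^{K_\sigma}(k,k)$ for $i=1,2$ have bounded dimension and top degree. This bounds the generators and relations of $K_\sigma$.

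(b) By Lemma 3.2.1, choose $\Sigma$ controlling $H_0\oplus H_1\oplus H_2$. For $U\subset U'$ as in the statement, consider the map from the bar complex of $S\otimes K_U$ to that of $S\otimes K_{U'}$. Its cone is a non-negative complex of free $S$-modules with no homology in degrees $\le2$. This remains true after applying $k\otimes_S-$. Thus $K_U\to K_{U'}$ induces an isomorphism on $\operatorname{Tor}_1(k,k)$ and a surjection on $\operatorname{Tor}_2(k,k)$. It is therefore onto. If $J$ is its kernel, the exact sequence
$$\operatorname{Tor}_2^{K_U}\to\operatorname{Tor}_2^{K_{U'}}\to J/K_U^+J\to\operatorname{Tor}_1^{K_U}\to\operatorname{Tor}_1^{K_{U'}}$$
shows that $J=0$. ∎

### 3.3. Closed pairs

The size of $\mathcal R$ is not bounded, since every subspace of $V_\sigma$ gives an object. We keep only the analogues of those elementary abelian subgroups that are the $p$-torsion in the center of their own centralizer; compare the centers of unstable algebras in [DW2, Hd].

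**Definition 3.3.1.** An object $\tau\in\mathcal R$ is *closed* if every inert morphism of $\mathcal R$ with source $\tau$ is invertible. Let $\mathcal I$ be a skeleton of the full subcategory of closed objects.

**Lemma 3.3.2.** *The inclusion $\mathcal I\subset\mathcal E$ has a left adjoint $\operatorname{cl}$, whose unit is inert.*

*Proof.* By (F2) it suffices to reflect an object $\sigma\in\mathcal R$. Choose an inert morphism $\iota\colon\sigma\to\sigma'$ in $\mathcal R$ with $\dim V_{\sigma'}$ maximal. Then $\sigma'$ is closed. We must show that every morphism $\alpha\colon\sigma\to\tau$ to a closed object extends uniquely over $\iota$.

Write $V_{\sigma'}=V_\sigma\oplus W$ and $V_\tau=V_\sigma\oplus W'$. Apply $T_{W'}$ to the isomorphism $K_\sigma\to K_{\sigma'}$ and compare components using (3.1.1). We find that there is a unique $h$ on $V_\sigma\oplus W\oplus W'$ extending both $f_{\sigma'}$ and $f_\tau$. We also find that the morphism from $\tau$ to $\rho=(V_\sigma\oplus W\oplus W',h)$ is inert.

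By the uniqueness of $h$, the pair $\rho$ is the pushout of $\iota$ and $\alpha$ in $\mathcal E$. So the extensions of $\alpha$ correspond to the retractions of $\tau\to\rho$, and hence to the retractions of $\tau\to\bar\rho$. This last morphism is inert, so it is invertible, and it has exactly one retraction. ∎

**Proposition 3.3.3.** *If $K$ is bounded, then $\mathcal I$ has boundedly many morphisms.*

*Proof.* For each of the boundedly many minimal primes $\mathfrak p$ of $K$, use (F1) to choose $\mu\in\mathcal R$ with $\ker f_\mu=\mathfrak p$. Every $\sigma\in\mathcal R$ maps to one of these. Indeed, $f_\sigma$ kills some $\mathfrak p$, and $T_{V_\sigma}$ preserves the injection $K/\mathfrak p\to S_{V_\mu}$. In degree zero this says that every map $K/\mathfrak p\to S_{V_\sigma}$ extends to $S_{V_\mu}$.

So a closed object is isomorphic to $(U,f_\mu|_U)$ for some $U\subset V_\mu$. Take $\Sigma$ from Proposition 3.2.2(b), and let $U'$ be the intersection of $V_\mu$ and all members of $\Sigma$ containing $U$. The inclusion $U\subset U'$ is inert, so $U=U'$. This bounds the number of objects.

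Let $F$ be the fraction field of $S_{V_\sigma}$. Distinct morphisms $\sigma\to\tau$ give distinct $F$-algebra maps $F\otimes_KS_{V_\tau}\to F$. Their number is at most the number of generators of $S_{V_\tau}$ over $K$, which is the length of $S_{V_\tau}/K^+S_{V_\tau}$. This is bounded by Lemma 2.1.2(b). ∎

### 3.4. The atlas

**Theorem 3.4.1.** *For every $N$ there is an $N'$ such that, for $p>N'$, every unstable algebra $K$ of complexity $\le N$ has an unstable atlas of size $\le N'$.*

*Proof.* We take the functors $V_\sigma$ and $K_\sigma$ on the category $\mathcal I$ of closed pairs. Endomorphisms in $\mathcal I$ are injective, hence invertible. The closure $o$ of the pair with $V=0$ is initial, and $K_o=K$. The size is bounded by Propositions 3.2.2 and 3.3.3; let $N'$ be a bound and let $p>N'$. Condition (i) follows from (F2). It remains to prove freeness and condition (ii). Fix $\sigma\in\mathcal I$ and put $V=V_\sigma$.

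*The action is free.* The image $B\subset S_V$ of the orbit map is a subcomodule, so it is closed under directional derivatives. Let $U\subset V$ be the common kernel of the linear forms in $B$. Let $b\in B$ be a form of polynomial degree $d$ with $0<d<p$. If $b|_U\ne0$, some derivative of $b$ of order $d-1$, in directions from $U$, is a linear form that does not vanish on $U$. This is impossible. Since $B$ is generated by such forms $b$, all of $B^+$ vanishes on $U$. As $f_\sigma$ is finite, $U=0$ and $B=S_V$.

*Condition (ii).* The argument follows the pattern of the decomposition theorems in [DW2, He]. Consider the complex
$$\mathcal C=\bigl(0\to K_\sigma\to C^0(\mathcal I_\sigma;K_{(-)})\to C^1(\mathcal I_\sigma;K_{(-)})\to\cdots\bigr)$$
of finitely generated unstable $K_\sigma$-modules. Let $g\colon K_\sigma\to S_W$ be a map of unstable algebras that does not factor through the orbit map. We claim that $T_g\mathcal C$ is exact.

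Let $h$ be the corresponding extension of $f_\sigma$, and put $\rho=(V\oplus W,h)$. Define a category $\mathcal J$ as follows. An object is a pair $(\alpha,h')$, where $\alpha\colon\sigma\to\tau$ lies in $\mathcal I_\sigma$ and $h'$ is an extension of $f_\tau$ to $V_\tau\oplus W$ with $(\alpha\oplus1)^*h'=h$. A morphism $(\alpha_1,h_1')\to(\alpha_2,h_2')$ is a morphism $\theta$ of $\mathcal I_\sigma$ with $(\theta\oplus1)^*h_2'=h_1'$.

A chain in $\mathcal J$ is determined by its image in $\mathcal I_\sigma$ and its last term. So by (3.1.1), $T_g\mathcal C$ is the augmented complex
$$K_\rho\to C^\bullet\bigl(\mathcal J;(\alpha,h')\mapsto T_{h'}K\bigr).$$

Define $L\colon\mathcal J\to\rho\downarrow\mathcal I$ by $L(\alpha,h')=\operatorname{cl}(V_\tau\oplus W,h')$. An object of $\rho\downarrow\mathcal I$ is a linear map $(\alpha,\beta)\colon V\oplus W\to V_\upsilon$ with $(\alpha,\beta)^*f_\upsilon=h$. Here $\alpha$ is not invertible. Otherwise $h=(1,\alpha^{-1}\beta)^*f_\sigma$, and $g$ would be the orbit map followed by $(\alpha^{-1}\beta)^*$. Thus $(\alpha,\beta)\mapsto(\alpha,(1,\beta)^*f_\upsilon)$ is a functor to $\mathcal J$. By Lemma 3.3.2 it is right adjoint to $L$.

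Restriction along a left adjoint preserves derived limits. Our coefficient functor is the restriction of $K_{(-)}$ along $L$, because the unit of $\operatorname{cl}$ is inert. Finally, $\rho\downarrow\mathcal I$ has the initial object $\operatorname{cl}\rho$, where $K_{(-)}$ takes the value $K_\rho$. This proves the claim.

Now let $H$ be a cohomology module of $\mathcal C$ and $\mathfrak p$ a minimal prime of its annihilator. By (F1), $\mathfrak p$ is the kernel of some $g\colon K_\sigma\to S_W$. The module $M=S_W\otimes_{K_\sigma}H$ has positive rank, so $M_W\ne0$ by (F3). But $M_W=S_W\otimes_{T_gK_\sigma}T_gH$. Hence $T_gH\neq0$, and $g$ factors through the orbit map.

It follows that $H$ is killed by a power of the kernel of the orbit map. This kernel contains the augmentation ideal of $K_\sigma^V$. By (2.2.1), $\mathcal C$ is the tensor product of $S_V$ with the complex (2.2.3). So each cohomology group of (2.2.3) is a finitely generated $K_\sigma^V$-module killed by a power of the augmentation ideal, and is finite-dimensional. Only finitely many of these groups are non-zero, by Lemma 2.2.5. ∎

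## 4. Divided power forms and spatial realization

We construct a strict functor from algebras to spaces that has the correct cohomology in low degrees, and rationally in all degrees. It is a variant of Sullivan's spatial realization, close in spirit to tame de Rham theory [CP]. Strict functoriality will let us apply it to an entire atlas. In this section $\Lambda$ is $\mathbb Z_p$ or $\mathbb Z[1/n]$, and $2$ is invertible in $\Lambda$. From now on spaces are simplicial sets.

### 4.1. The divided power de Rham complex

We recall the construction from [Ca, Mi]. Let $E$ be the simplicial module whose $q$-simplices are the functions $\{0,\dots,q\}\to\Lambda$. Let $s$ be the constant function $1$, and let $\bar E=E/\Lambda s$. Put
$$\Omega^j(w)=\Gamma^{w-j}(E)\otimes\textstyle\bigwedge^j\bar E,\qquad d(e^{[m]})=e^{[m-1]}\otimes\bar e,$$
where $\Gamma$ denotes divided powers. The sum $\Omega$ is a simplicial commutative differential graded algebra, with a second grading by the *weight* $w$. Choosing a basis of $E_q$ that contains $s$ shows that
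$$0\to\Lambda s^{[w]}\to\Omega^0(w)\to\dots\to\Omega^w(w)\to0 \tag{4.1.1}$$
is exact. The simplicial module $E$ is simplicially contractible, hence so is $\Omega^j(w)$ for $j<w$. Therefore the closed forms $\Omega^j_{\rm cl}(w)$ form a $K(\Lambda,j)$ for $j\le w$.

A simplicial module $F$ defines a presheaf on the category of simplices of any space $X$. Its sections are the maps $X\to F$, and we write $R\Gamma(X;F)$ for the derived sections. For constant $F$ these compute ordinary cohomology. A contractible $F$ has no higher cohomology, because a surjection with contractible kernel is a trivial fibration.

By (4.1.1), $R\Gamma(X;\Omega(w))$ computes $H^*(X;\Lambda)$. So a closed form $\omega\colon X\to\Omega^j_{\rm cl}(w)$ has a class $\{\omega\}\in H^j(X;\Lambda)$, and for $j\le w$ every class arises in this way. In particular, the class of the tautological form on $\Omega^j_{\rm cl}(w)$ is a fundamental class. Multiplication of forms is a pairing of the resolutions (4.1.1). Hence, for closed forms of weights $w$ and $w'$,
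$$\{\omega\omega'\}=\binom{w+w'}{w}\{\omega\}\{\omega'\}. \tag{4.1.2}$$

### 4.2. Weighted Sullivan algebras

**Definition 4.2.1.** A *weighted Sullivan algebra* is a commutative differential graded $\Lambda$-algebra $M$ with a weight grading preserved by $d$, which is free on a sequence of homogeneous generators such that:

- a generator of degree $m$ and weight $u$ satisfies $2\le m\le u\le2m$;
- the weights are non-decreasing, and each occurs finitely often;
- the differential of each generator is a polynomial in the earlier ones.

Its *realization* $\langle M\rangle$ has as $q$-simplices the weight-preserving maps of differential graded algebras $M\to\Omega_q$.

Adjoining a generator of degree $m$ and weight $u$ has the effect of pulling back the surjection $d\colon\Omega^m(u)\to\Omega^{m+1}_{\rm cl}(u)$. This is a principal fibration with fibre $K(\Lambda,m)$. So $\langle M\rangle$ is a simply connected Kan complex whose homotopy groups are finitely generated $\Lambda$-modules. For $\Lambda=\mathbb Z_p$ it is $p$-complete. For $\Lambda=\mathbb Z[1/n]$ and $p\nmid n$, induction along the tower shows that $\langle M\rangle\to\langle M\otimes\mathbb Z_p\rangle$ is a mod $p$ homology equivalence.

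Let $M[w]=\bigoplus_{v\le w}M(v)s^{[w-v]}$, where $M(v)$ is the part of weight $v$. Each element of $M$ defines a form on $\langle M\rangle$. We obtain maps
$$\phi_w\colon M[w]\to R\Gamma(\langle M\rangle;\Omega(w)).$$

**Proposition 4.2.2.** *After inverting $w!$, the map $\phi_w$ induces an isomorphism on $H^j$ for $j\le w/2$.*

*Proof.* Call a group *negligible* if it is killed by a power of $w!$. We show that the cone of $\phi_w$ has negligible cohomology in degrees $\le w/2$. Generators of large weight affect neither side in these degrees. So we may assume that there are finitely many generators and use induction on their number, for all $w$ at once. The case $M=\Lambda$ is (4.1.1).

Let $M'$ be obtained from $M$ by adjoining a generator $x$ of degree $m$ and weight $u$, and let $\pi\colon\langle M'\rangle\to\langle M\rangle$ be the projection. For a simplex $\theta\colon M\to\Omega_q$, let $\mathcal G(\theta)$ be the weight $w$ part of $\Omega_q\otimes_MM'$. The map $\phi_w$ for $M'$ factors as
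$$M'[w]\to R\Gamma(\langle M\rangle;\mathcal G)\to R\Gamma(\langle M\rangle;R\pi_*\Omega(w))=R\Gamma(\langle M'\rangle;\Omega(w)).$$

Filter the first map by the powers $x^i$. The $i$-th quotient is the map $\phi_{w-iu}$ for $M$, shifted by $im$. Its cone has negligible cohomology in degrees $\le(w-iu)/2+im$. This bound is at least $w/2$, since $u\le2m$.

For the second map, fix $\theta$ and choose $\xi\in\Omega^m_q(u)$ with $d\xi=\theta(dx)$. The cohomology of $\mathcal G(\theta)$ is free on the elements $s^{[w-iu]}(x-\xi)^i$ with $iu\le w$, where $i\le1$ if $m$ is odd. The pullback of $\pi$ to the simplex is $\Delta^q\times\Omega^m_{\rm cl}(u)$, and $x-\xi$ is the tautological form. Let $\iota$ be its class. By (4.1.2), the $i$-th basis element maps to
$$\frac{w!}{(w-iu)!\,(u!)^i}\;\iota^i\in H^{im}(K(\Lambda,m);\Lambda).$$
Thus the map on cohomology is injective.

By Cartan's calculation, $H^*(K(\Lambda,m);\Lambda)[1/w!]$ is spanned by the powers of $\iota$ in degrees $\le w$. Also $im\le w/2$ implies $iu\le w$. So in each degree $\le w/2$ the cokernel is killed by a power of $w!$ that does not depend on $\theta$. The hypercohomology spectral sequence gives the required statement for the second map. ∎

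### 4.3. The space attached to an algebra

The algebra $S_V$ is a weighted Sullivan algebra with zero differential and weight equal to degree. Its realization $B_V=V\otimes\Omega^2_{\rm cl}(2)$ is a simplicial abelian group of type $K(V,2)$. We identify $S_V$ with $H^*(B_V;\Lambda)$ by sending $y\in V^*$ to $\{y\}/2$.

**Proposition 4.3.1.** *Suppose that $N!$ is invertible in $\Lambda$. There is a contravariant functor $Z$ from degreewise free $\Lambda$-algebras of complexity $\le N$ to pointed simply connected Kan complexes, together with a natural ring homomorphism $\phi\colon A\to H^*(Z(A);\Lambda)$, with the following properties.*

*(a) The homotopy groups of $Z(A)$ are finitely generated $\Lambda$-modules. In degree $j$, the map $\phi$ becomes an isomorphism after inverting $(2j)!$.*

*(b) If $\Lambda=\mathbb Z[1/n]$ and $p\nmid n$, there is a mod $p$ homology equivalence $Z(A)\to Z(A\otimes\mathbb Z_p)$ compatible with $\phi$.*

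*(c) An action of $V$ on $A$ induces an action of $B_V$ on $Z(A)$, naturally in $A$ and $V$, and $\phi$ is a map of $S_V$-comodules. If the action on $A$ is free, there is an equivariant map $Z(A)\to B_V$.*

*Proof.* We use a lattice in the standard bar–cobar resolution of rational homotopy theory [Qu]. Divide $\bigoplus_{r\ge1}(A^+)^{\otimes r}$ by the signed shuffle products and then by torsion. Let $M(A)$ be the free graded commutative algebra on the result. The generator $[a_1|\dots|a_r]$ has weight $u=\sum|a_i|$ and degree $u-r+1$, and
$$d[a_1|\dots|a_r]=\sum_{i=1}^{r-1}(-1)^{i-1}\bigl([a_1|\dots|a_ia_{i+1}|\dots|a_r]-[a_1|\dots|a_i][a_{i+1}|\dots|a_r]\bigr).$$
Order a basis of generators by weight and then by $r$. Since $u\ge2r$, this makes $M(A)$ a weighted Sullivan algebra. Put $Z(A)=\langle M(A)\rangle$, pointed by the augmentation.

After inverting $v!$, the cohomology of $M(A)$ in weight $v>0$ is $A^v$, placed in degree $v$ and represented by the elements $[a]$. To see this, filter by the total number of letters $a_i$. The part with one letter is $A^v$. The quotient with $r\ge2$ letters is obtained by tensoring $(A^+)^{\otimes r}$ with the arity $r$ Koszul complex of the commutative and Lie operads, and taking coinvariants under the symmetric group. That Koszul complex is acyclic over $\mathbb Z$ [Fr], and $r!$ is invertible because $r\le v$.

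For $a\in A^j$, the generator $[a]$ is a closed form of degree and weight $j$. Put
$$\phi(a)=\{[a]\}/j!\in H^j(Z(A);\Lambda)[1/j!].$$
As $[ab]-[a][b]$ is exact, (4.1.2) shows that $\phi(ab)=\phi(a)\phi(b)$ after inverting $|ab|!$. The generators and relations of $A$ lie in degrees $\le N$, where no denominators are needed. So there is a unique ring homomorphism $\phi\colon A\to H^*(Z(A);\Lambda)$ given by this formula in degrees $\le N$. It is natural, and it agrees with the formula in degree $j$ after inverting $j!$.

Proposition 4.2.2 with $w=2j$ now gives (a). Part (b) follows because $M(A)\otimes\mathbb Z_p=M(A\otimes\mathbb Z_p)$.

For (c), extend the brackets multilinearly to all of $A$ by putting $[1]=1$, and $[a_1|\dots|a_r]=0$ if $r\ge2$ and some $a_i$ is $1$. The formula for $d$ remains valid. Writing $\kappa(a)=\sum a'\otimes a''$, define
$$M(A)\to S_V\otimes M(A),\qquad[a_1|\dots|a_r]\mapsto\sum a_1'\cdots a_r'\otimes[a_1''|\dots|a_r''].$$
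This respects shuffles and weights, commutes with $d$, and is a coaction. It therefore induces an action of $B_V$ on $Z(A)$. By (4.1.2), $\phi$ respects the coactions on generators, and hence everywhere. If the action is free, the forms $[y_1],\dots,[y_r]$, for $y_i$ as in (2.2.1), define an equivariant map to $B_V$. ∎

## 5. Realizing an atlas

We now modify the spaces $Z(A_\sigma)$ so that their cohomology is correct in all degrees. Subsection 5.1 provides an equivariant, relative form of the homology sections of Eckmann and Hilton. Subsection 5.2 carries out the construction. Homology and cohomology have coefficients in $\mathbb F_p$ unless others are shown.

### 5.1. Equivariant homology sections

**Lemma 5.1.1.** *Let $G$ be a finite group of order prime to $p$ and $Y\to Z$ a map of $G$-spaces. Suppose that $Z$ is a simply connected $p$-complete Kan complex with a fixed point, and that $H_{m+1}(Z,Y)=0$ for some $m\ge2$. Then there is an equivariant factorization $Y\subset X\to Z$ such that:*

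*(a) $X$ is simply connected, and $G$ acts freely on the simplices of $X$ outside $Y$;*

*(b) $H_j(X,Y)\to H_j(Z,Y)$ is an isomorphism for $j\le m$, and $H_j(X,Y)=0$ for $j>m$.*

*Proof.* Attach free $G$-cells of dimension $\le m+1$ to $Y$ to obtain an $(m+1)$-connected map $X_1\to Z$. Then (b) holds for $X_1$ except in degree $m+1$. The functorial factorization of [Bo] gives equivariant maps $X_1\subset X_2\to Z$, where $X_2$ is the $p$-completion of $X_1$ and the second map is a fibration.

The fibre $F$ over the fixed point is an $m$-connected $p$-complete $G$-space. By the Hurewicz theorem, $H_{m+2}(Z,X_2)=\pi_{m+1}(F)/p$. Since $H_{m+1}(Z,Y)=0$, the natural map
$$\pi_{m+1}F\to Q:=H_{m+1}(X_2,Y)$$
is onto. We shall construct a connected $G$-space $P$ and an equivariant map $P\to F$ under which $\tilde H_*(P)$ maps isomorphically onto $Q$.

We work in the homotopy theory of $G$-spaces with the underlying weak equivalences. The homotopy groups of $F$ are $\mathbb Z_p[G]$-modules, so they have no higher $G$-cohomology. Thus $F$ has a homotopy fixed point, and we may regard it as pointed.

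The module $Q$ is semisimple, so it is a direct sum of modules $\mathbb F_p[G]e$ with $e\in\mathbb Z_p[G]$ idempotent. Fix a summand and lift its generator to $x\in e\,\pi_{m+1}F$. Let $P_0$ be the $p$-completion of $G_+\wedge S^{m+1}$. Pointed equivariant homotopy classes from $P_0$ to a $p$-complete $G$-space correspond to elements of $\pi_{m+1}$ of that space, and $\pi_{m+1}P_0=\mathbb Z_p[G]$.

So $e$ defines a map $\epsilon\colon P_0\to P_0$, and $x$ defines a map $\chi\colon P_0\to F$. Since $ex=x$, we have $\chi\epsilon\simeq\chi$. Hence $\chi$ extends over the telescope of $\epsilon$, whose reduced homology is $\mathbb F_p[G]e$ in degree $m+1$. Let $P$ be the wedge of these telescopes over all summands.

After replacing $P$ by a free $G$-space, we may assume that $P\to F$ is strictly equivariant. Attach the cone on $P$ to $X_2$, and map the cone to the fixed point of $Z$. The resulting space $X_3$ is simply connected and satisfies (b). Finally, factor $Y\to X_3$ as a relative free $G$-complex $Y\subset X$ followed by a weak equivalence. ∎

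### 5.2. The construction

**Theorem 5.2.1.** *Let $A$ be a $\mathbb Z_p$-algebra with an atlas of size and threshold $\le N$, where $N\ge2$ and $p>4N+4$. Then there are a simply connected $p$-complete space $X$ and a map $X\to Z(A)$ such that the composite*
$$A\xrightarrow{\phi}H^*(Z(A);\mathbb Z_p)\to H^*(X;\mathbb Z_p)$$
*is an isomorphism. If the reduction of the atlas modulo $p$ is an unstable atlas, then $A/p\to H^*(X;\mathbb F_p)$ is an isomorphism of unstable algebras.*

*Proof.* Write $K_\sigma=A_\sigma/p$, $Z_\sigma=Z(A_\sigma)$ and $B_\sigma=B_{V_\sigma}$. A morphism $\alpha\colon\sigma\to\tau$ induces maps $\alpha_*\colon B_\sigma\to B_\tau$ and $\alpha^*\colon Z_\tau\to Z_\sigma$, and
$$\alpha^*(\alpha_*(b)\cdot z)=b\cdot\alpha^*(z). \tag{5.2.2}$$

We construct a contravariant functor $\sigma\mapsto X_\sigma$, with actions of the $B_\sigma$ satisfying (5.2.2), and a natural equivariant map $X_\sigma\to Z_\sigma$. It will have two properties:

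1. Each $X_\sigma$ is simply connected, and the map $\phi_\sigma\colon K_\sigma\to H^*(X_\sigma)$ induced by $\phi$ is an isomorphism.
2. In each simplicial degree, the functor is a coproduct of representable functors $\mathcal I(-,\upsilon)$.

We treat the objects one at a time. Fix $\sigma$, and assume that all targets of non-invertible morphisms out of $\sigma$ have been treated. Put $V=V_\sigma$, $B=B_\sigma$ and $G=\operatorname{Aut}(\sigma)$.

*Step 1: the colimit.* Let
$$Y=\operatorname*{colim}_{(\sigma\to\tau)\in\mathcal I_\sigma^{\rm op}}X_\tau.$$
The group $B$ acts on the term indexed by $\alpha$ through $\alpha_*$. The group $G$ acts by precomposition on the indices. These actions satisfy (5.2.2), and there is an equivariant map $Y\to Z_\sigma$.

The restriction of $\mathcal I(-,\upsilon)$ to $\mathcal I_\sigma$ is the coproduct of the functors represented by the morphisms $\sigma\to\upsilon$. So by (2), $Y$ is also the homotopy colimit.

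Choose an equivariant map $Z_\sigma\to B$ by Proposition 4.3.1(c). Every $B$-space $P$ over $Z_\sigma$ then splits naturally, and
$$P\cong B\times P/B,\qquad H^*(P/B)=H^*(P)^V. \tag{5.2.3}$$
Put $\bar Z=Z_\sigma/B$ and $\bar Y=Y/B$. The space $\bar Z$ is a retract of $Z_\sigma$, so it is a simply connected $p$-complete Kan complex. Its base point is fixed by $G$. The space $\bar Y$ is the homotopy colimit of the spaces $X_\tau/B$.

*Step 2: two overlapping ranges.* By (5.2.3), $\phi$ induces maps
$$K_\sigma^V\to H^*(\bar Z)\to H^*(\bar Y).$$
As $p>4N+4$, Proposition 4.3.1(a) shows that $\phi$ is an isomorphism over $\mathbb Z_p$ in degrees $\le2N+2$. So the first map is an isomorphism in degrees $\le2N+1$.

By (1) and (5.2.3), the spectral sequence of the homotopy colimit [BK] has the form
$$E_2^{s,t}=\lim\nolimits^s_{\mathcal I_\sigma}(K_\tau^V)^t\ \Longrightarrow\ H^{s+t}(\bar Y).$$
In internal degrees $t>N$, the complex (2.2.3) is an exact complex of free $\mathbb Z_p$-modules, so it remains exact modulo $p$. Thus for $t>N$ we have $E_2^{0,t}=(K_\sigma^V)^t$ and $E_2^{s,t}=0$ for $s>0$. Moreover, $E_2^{s,t}=0$ for $s\ge N$, by Lemma 2.2.5. It follows that the composite $K_\sigma^V\to H^*(\bar Y)$ is an isomorphism in degrees $\ge2N$.

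Hence $H^*(\bar Z)\to H^*(\bar Y)$ is an isomorphism in degrees $2N$ and $2N+1$, and $H_{2N+1}(\bar Z,\bar Y)=0$.

*Step 3: the new space.* Apply Lemma 5.1.1 with $m=2N$ to obtain $\bar Y\subset\bar X\to\bar Z$. Then $H^j(\bar Z)\cong H^j(\bar X)$ for $j\le2N$, and $H^j(\bar X)\cong H^j(\bar Y)$ for $j>2N$. By Step 2, the map $K_\sigma^V\to H^*(\bar X)$ is an isomorphism in every degree.

Define $X_\sigma=\bar X\times_{\bar Z}Z_\sigma$, with $G$ acting diagonally and $B$ acting on the second factor. It contains $Y=\bar Y\times_{\bar Z}Z_\sigma$. This gives the structure maps $X_\tau\to X_\sigma$, and extends the functor and the natural map to $\sigma$. Property (1) follows from (2.2.1) and (5.2.3). Property (2) holds because $G$ acts freely on the simplices outside $Y$. This completes the induction.

*Step 4: Steenrod operations.* Suppose that the $K_\sigma$ form an unstable atlas. We show, by induction in the same order, that $\phi_\sigma$ commutes with the operations. The Bockstein vanishes for degree reasons.

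By (2.2.1), $K_\sigma$ is generated by $K_\sigma^V$ and elements of degree $2$. On the latter the operations are forced by instability. Let $a\in K_\sigma^V$ and $i\ge1$, and consider
$$\delta=P^ia-\phi_\sigma^{-1}P^i\phi_\sigma(a).$$
The coactions on $K_\sigma$ and $H^*(X_\sigma)$ commute with the respective operations, and $\phi_\sigma$ is a comodule map. So $\delta$ lies in $K_\sigma^V$. By induction, $\delta$ maps to zero in $K_\tau$ under every non-invertible morphism $\sigma\to\tau$. Its degree is at least $2p-2>N$, where (2.2.3) is exact modulo $p$. Hence $\delta=0$, and the Cartan formula completes the argument.

Finally, let $X$ be the $p$-completion of $X_o$. The map to $Z(A)$ extends over $X$. The mod $p$ cohomology of $X$ is even and of finite type. So $H^*(X;\mathbb Z_p)$ is finitely generated and free in each degree, with reduction $H^*(X)$. By Nakayama's lemma, $A\to H^*(X;\mathbb Z_p)$ is an isomorphism. ∎

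## 6. The main results

Subsection 6.1 combines the preceding sections at one prime. Subsection 6.2 assembles the spaces obtained at different primes. Subsection 6.3 gives examples, including one which shows that odd degrees must be excluded.

### 6.1. Realization at a large prime

**Theorem 6.1.1.** *For every $N$ there is a number $p_0(N)$ with the following property. If $p>p_0(N)$, then every evenly graded connected unstable $\mathcal A_p$-algebra $K$ of complexity $\le N$ is isomorphic, as an unstable algebra, to the mod $p$ cohomology of a simply connected space.*

*Proof.* Take $N'\ge2$ from Theorem 3.4.1. Apply Proposition 2.3.1 to $N'$ to obtain $n$, $D$ and the rings $\Lambda_i$. Put $p_0(N)=\max(n,\,4N'+4,\,4D+4)$.

For $p>p_0(N)$, the algebra $K$ has an unstable atlas of size $\le N'$. Its underlying atlas is the base change of one of the given families along a homomorphism $\Lambda_i\to\mathbb F_p$. Since $\Lambda_i$ is smooth over $\mathbb Z$, this homomorphism lifts to $\mathbb Z_p$. We obtain an atlas over $\mathbb Z_p$, of size $\le N'$ and threshold $\le D$, that reduces to the atlas of $K$. Theorem 5.2.1 applies to it. ∎

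**Theorem 6.1.2.** *Let $R$ be a finitely generated algebra over $\mathbb Z$. There is a non-zero polynomial $f_R\in\mathbb Z[t]$ such that, for all but finitely many primes $p$, the following are equivalent:*

1. *$R/p$ admits the structure of an unstable $\mathcal A_p$-algebra;*
2. *$R/p\cong H^*(X;\mathbb F_p)$ for some space $X$;*
3. *$R\otimes\mathbb Z_p\cong H^*(X;\mathbb Z_p)$ for some space $X$;*
4. *$f_R$ has a root modulo $p$.*

*The set of such primes has positive density if $R\otimes\mathbb C$ has an atlas, and is finite otherwise.*

*Proof.* Let $R$ have complexity $\le N$, and choose $N'\ge N$ as in Theorem 3.4.1. If $R\otimes\mathbb C$ has an atlas, enlarge $N'$ so that it bounds the size of one. Let $\Lambda_1,\dots,\Lambda_r$ be the rings given by the last part of Proposition 2.3.1 for $R$ and $N'$. Consider the further condition

5. some $\Lambda_i$ admits a homomorphism to $\mathbb F_p$.

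For large $p$ the ring $R$ has no $p$-torsion, by generic freeness. So (3) implies (2), and clearly (2) implies (1). The proof of Theorem 6.1.1 shows that (1) implies (5) and that (5) implies (3).

The comparison of (5) with (4) is an argument of Ax [Ax]. Let $E_i$ be the algebraic closure of $\mathbb Q$ in the fraction field of $\Lambda_i$. The ring $\Lambda_i\otimes\mathbb Q$ is normal, so it contains $E_i$ and is geometrically integral over $E_i$. Away from finitely many primes, $\operatorname{Spec}\Lambda_i$ is therefore a scheme over the integers of $E_i$ with geometrically integral fibres. By the Lang–Weil estimate, all but finitely many of these fibres have a rational point.

So for large $p$, a homomorphism $\Lambda_i\to\mathbb F_p$ exists if and only if $E_i$ has a prime of norm $p$. This happens if and only if the minimal polynomial $f_i$ of an integral primitive element of $E_i$ has a root modulo $p$. Take $f_R=f_1\cdots f_r$.

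Finally, each $\Lambda_i$ embeds in $\mathbb C$, so $r>0$ if and only if $R\otimes\mathbb C$ has an atlas. In that case the Chebotarev density theorem applies. Otherwise $f_R=1$. ∎

### 6.2. Assembling the primes

**Theorem 6.2.1.** *For a finitely generated algebra $R$ over $\mathbb Z$, the following are equivalent:*

1. *$R/p$ admits the structure of an unstable $\mathcal A_p$-algebra for all but finitely many $p$;*
2. *there are an integer $n\ge1$ and a simply connected space $X$ with $H^*(X;\mathbb Z[1/n])\cong R[1/n]$.*

*Proof.* If (2) holds, then $H^*(X;\mathbb F_p)\cong R/p$ whenever $p\nmid n$ and $R$ has no $p$-torsion. This gives (1).

Assume (1). By the proof of Theorem 6.1.2, we can choose $N$ and a multiple $n$ of $N!$ such that $R[1/n]$ is degreewise free of complexity $\le N$, and Theorem 5.2.1 applies to $R\otimes\mathbb Z_p$ for all $p\nmid n$. Put $Z=Z(R[1/n])$ and $Z_p=Z(R\otimes\mathbb Z_p)$. Let $X_p\to Z_p$ be the map given by Theorem 5.2.1, and let $F_p$ be its homotopy fibre. The spaces $X_p$, $Z_p$ and $F_p$ are $p$-complete, with finitely generated $\mathbb Z_p$-modules as homotopy groups.

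By Proposition 4.3.1(a), the map $X_p\to Z_p$ is an isomorphism on $H^j(-;\mathbb Z_p)$ for $j<p/2$. So $F_p$ is simply connected, and its connectivity tends to infinity with $p$.

By the same proposition, the map is an isomorphism on $H^*(-;\mathbb Z_p)\otimes\mathbb Q$ in all degrees. The Serre spectral sequence gives $\tilde H^*(F_p;\mathbb Z_p)\otimes\mathbb Q=0$. Hence the homotopy groups of $F_p$ are finite $p$-groups. Indeed, if $\pi_mF_p$ were the first infinite one, passing to the $(m-1)$-connected cover would not change $H^*(-;\mathbb Z_p)\otimes\mathbb Q$, and the cover would have a non-zero class in degree $m$. It follows that $\prod_{p\nmid n}F_p$ has finite homotopy groups, of order prime to $n$.

Define $X$ by the homotopy pullback square
$$\begin{array}{ccc}X&\longrightarrow&\prod_{p\nmid n}X_p\\ \downarrow&&\downarrow\\ Z&\longrightarrow&\prod_{p\nmid n}Z_p.\end{array}$$
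Then $X$ is simply connected, and its homotopy groups are finitely generated $\mathbb Z[1/n]$-modules. For $p\nmid n$, both $Z\to Z_p$ and the projection $\prod_qF_q\to F_p$ are mod $p$ homology equivalences. Hence so is $X\to X_p$.

Thus $H^*(X;\mathbb F_p)$ is even for all $p\nmid n$, and $H^*(X;\mathbb Z[1/n])$ is finitely generated and free in each degree. The ring homomorphism
$$R[1/n]\xrightarrow{\phi}H^*(Z;\mathbb Z[1/n])\to H^*(X;\mathbb Z[1/n])$$
is an isomorphism modulo every $p\nmid n$, by Proposition 4.3.1(b). It is therefore an isomorphism. ∎

### 6.3. Examples

**Corollary 6.3.1.** *Let $R=\mathbb Z[x_1,\dots,x_r]/J$ with $|x_i|=2$, where $J$ is obtained from ideals generated by linear forms by finitely many sums, products and intersections. Then $R[1/n]$ is a cohomology ring over $\mathbb Z[1/n]$ for some $n$. This applies in particular to the coordinate ring of any rational subspace arrangement.*

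*Proof.* By generic freeness, the construction of $J$ commutes with reduction modulo almost all primes. Ideals generated by linear forms are closed under the Steenrod operations, and sums, products and intersections preserve this property. Apply Theorem 6.2.1. ∎

**Example 6.3.2.** Let $R=\mathbb Z[x,y]/(x^3-2y^3)$ with $|x|=|y|=2$. The operations on $x$ and $y$ are forced. By (F1), $R/p$ admits an unstable structure for odd $p$ exactly when $x^3-2y^3$ is a product of linear forms over $\mathbb F_p$. So we may take $f_R=t^6+108$, a root of which generates the splitting field of $t^3-2$. This field is not abelian over $\mathbb Q$. Hence the primes at which $R$ is realizable are not described by congruences.

We finish with an algebra that has elements of odd degree. Let $p$ be odd and $V=\mathbb F_p^3$. Write $H^*(BV)=S\otimes\bigwedge(x_1,x_2,x_3)$, where $S=\mathbb F_p[y_1,y_2,y_3]$ and $y_i=\beta x_i$. Let $M\subset(\Sigma^4H^*(BV))^{\oplus2}$ be the free $S$-submodule on
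$$a_1=(1,0),\quad a_2=(0,1),\quad b_1=(x_1,x_2),\quad b_2=(x_2,x_3).$$
The positive reduced powers vanish on these elements, $\beta a_i=0$, and
$$\beta b_1=y_1a_1+y_2a_2,\qquad\beta b_2=y_2a_1+y_3a_2.$$
So $M$ is an unstable $S$-module. Since it is a suspension, the square-zero extension $K=S\oplus M$ is an unstable algebra. It is simply connected, and the presentation of its underlying algebra does not depend on $p$.

**Proposition 6.3.3.** *The unstable algebra $K$ is not realizable, for any odd prime $p$.*

*Proof.* Suppose that $K\cong H^*(X;\mathbb F_p)$. Since $K^1=0$, we may assume that $X$ is simply connected and $p$-complete [BK, VII.3.2]. Since $K^3=0$, the classes $y_i$ lift to a map $q\colon X\to B=K(\mathbb Z_p^3,2)$. As $K$ is free over $S$, the fibre $F$ of $q$ has mod $p$ cohomology with basis $1,a_1,a_2,b_1,b_2$ and trivial Bockstein.

Let $f$ be the composite $K\to S\subset H^*(BV)$. The module $M$ is an extension of suspensions of $S$, so $K\to T_fK$ is an isomorphism. By Lannes' theorems [La, §3], $f$ is induced by a map $BV\to X$, and evaluation $\operatorname{map}(BV,X)_f\to X$ is an equivalence. The same holds for $B$.

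Take homotopy orbits for the translation action of $BV$ on these mapping spaces. This exhibits $q$ as the pullback of a fibration $q'\colon X'\to B'$ along a principal fibration $B\to B'$ with fibre $BV$. The fibre inclusion $BV\to B$ is injective on $H^2(-;\mathbb F_p)$. It follows that $B'\simeq K(\mathbb Z_p^3,2)$ and that $B\to B'$ is multiplication by $p$. We use the same letters $y_i$ for the corresponding classes on $B'$.

Restrict $q'$ to the $i$-th basis sphere $S^2\to B'$, and let $\theta_i\colon C^*(F;\mathbb Z_p)\to C^{*-1}(F;\mathbb Z_p)$ be the Wang map of this restriction. The corresponding restriction of $q$ has Wang map $p\theta_i$. The cochains on its total space are therefore modelled by $C^*(F)\oplus y_iC^*(F)$, with differential $c\mapsto dc+p\,y_i\theta_i(c)$ on the first summand.

The class $b_j$ lifts to a mod $p^2$ class on $F$. So its Bockstein in this total space is $y_i\theta_i(b_j)$. Consequently the differential $d_2b_j=\sum_iy_i\theta_i(b_j)$ in the mod $p$ Serre spectral sequence of $q'$ is given, up to a common sign, by the formulas for $\beta b_j$ above.

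This differential is injective on $Sb_1\oplus Sb_2$. So the $E_3$-term lies in even total degrees, and the spectral sequence collapses there. Thus $H^*(X')/S$ is an evenly graded unstable $S$-module isomorphic to the cokernel of
$$\begin{pmatrix}y_1&y_2\\y_2&y_3\end{pmatrix}.$$
Its support is the irreducible quadric $y_1y_3=y_2^2$. This contradicts (F1). ∎
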